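\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\bG}{\mathbf G}
\newcommand{\bH}{\mathbf H}
\newcommand{\bX}{\mathbf X}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\q}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fm}{\mathfrak m}
\newcommand{\ft}{\mathfrak t}
\newcommand{\U}{\mathfrak U}
\newcommand{\Z}{\mathfrak Z}
\newcommand{\Mo}{\mathfrak M}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
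\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\gr}{gr}

\begin{document}

\title[The orbit method for reductive homogeneous spaces]{The regular representation on a reductive homogeneous space. Coadjoint orbits and discrete series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X=G/H$ be a homogeneous space of a real reductive algebraic group with reductive isotropy group, not necessarily symmetric or spherical. It is shown that every irreducible representation in the support of $L^2(X)$ is a summand of a representation attached, by parabolic and weakly fair cohomological induction, to a semisimple coadjoint orbit in the closure of the moment image of $T^*X$. Harris and Oshima had proved this asymptotically and away from the walls. For a discrete series representation of $X$ the orbit is elliptic, and no parabolic induction is needed. Up to the passage to the closure, this is Kobayashi's conjecture on the exhaustion of the discrete series.
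\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $G$ be an open subgroup of the real points of a connected reductive $\R$-group $\bG$, let $\bH\subset\bG$ be a reductive $\R$-subgroup, and let $H$ be open in $G\cap\bH(\R)$. In this paper, the irreducible constituents of the regular representation of $G$ on $X=G/H$ are described in terms of the cotangent bundle of $X$.

Parthasarathy and Ramacher \cite{PR} attached a distribution character to the regular representation on the Oshima compactification of a Riemannian symmetric space. They proposed to do the same for more general $G$-spaces, see also \cite{CPR}. Behind this lies the question of how the geometry of an action determines the representations which occur in it. For nilpotent groups the answer is Kirillov's \cite{Ki}: a representation lies in the support of $L^2(X)$ when its coadjoint orbit lies in the closure of the moment image of $T^*X$. For reductive symmetric spaces, the Plancherel formula is built from the discrete series, which was constructed by Flensted-Jensen \cite{FJ} and exhausted by Oshima and Matsuki \cite{OM}.

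Less is known for other spaces. For real spherical spaces, the Plancherel decomposition was reduced to twisted discrete series in \cite{DKKS}, and the infinitesimal characters of discrete series lie in a lattice \cite{KKOS1}. For general $X$ there are criteria for temperedness and square integrability \cite{BK,MaO}. The closest earlier result is due to Harris and Oshima \cite{HO}, who extended \cite{HW}. They attach to $X$ a Levi subalgebra $\fl_X$, and show that a representation in $\supp L^2(X)$ whose infinitesimal character is far from the walls is the quantization of an orbit with stabilizer of type $\fl_X$. These orbits fill out the moment image asymptotically. They ask what the remaining representations are \cite[Question 2]{HO}. Kobayashi conjectured that every discrete series representation of $X$ is a quantization of an elliptic orbit meeting $\h^\perp$ \cite[Conjecture 3.9]{Ko}.

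We prove an exact statement which covers all parameters. Put
\[
\Mo=\overline{\Ad^*(G)\, i\h_\R^\perp}\subset i\g_\R^* .
\]
Consider a real parabolic subgroup $P=MN$, a $\theta$-stable parabolic subalgebra of $\fm$ whose Levi subgroup $L$ is of type $\fl_X$, and a unitary character $\chi$ of $L$ in the weakly fair range. These define a unitary representation $I(\chi)=\Ind_P^G\mathcal R(\chi)$, where $\mathcal R$ is cohomological induction, and a semisimple element $\lambda(\chi)\in i\g_\R^*$. Theorem \ref{thm:1} states that
\[
\pi\in\supp L^2(X)\quad\Longrightarrow\quad \pi\subset I(\chi)\ \text{ for some such $\chi$ with }\ \lambda(\chi)\in\Mo .
\]
Theorem \ref{thm:2} states that if $\pi$ is a subrepresentation of $L^2(X)$, one can take $P=G$ and $\lambda(\chi)$ elliptic. Thus every discrete series representation of $X$ is a summand of a weakly fair derived functor module. For reductive $H$, this answers the question of Harris and Oshima once weakly fair parameters are admitted. It also proves Kobayashi's conjecture for algebraic $H$, with the moment image replaced by its closure. We can remove the closure only for generic parameters, see Remark \ref{rem:1}. We do not determine which $I(\chi)$ actually occur.

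The proof moves $\pi$ away from the walls by translation functors, applies \cite{HO} there, and moves back. Translation was proposed as a tool for real spherical spaces in \cite{KKOS2}. The main difficulty is to show that an $H$-invariant functional survives translation away from the origin. This fails for line bundles: a line bundle over $\mathrm{SL}(2,\R)/\mathrm{SO}(2)$ can carry discrete series, but only finitely many. We prove it by geometric invariant theory on the cotangent bundle of the flag variety, using a weight computation modelled on McGerty and Nevins \cite{MN}. The second difficulty is that eigenfunctions on a non-spherical space have no known asymptotic expansions. We use an identity between spectral measures instead. For the discrete series we also use, as in \cite{PR}, the meromorphic continuation of complex powers.

The paper is organized in the following way. Section \ref{sec:2} collects known results, and Section \ref{sec:3} proves an inequality for the weights of $\h$. The algebraic part of the proof occupies Sections \ref{sec:4} and \ref{sec:5}, and the spectral measures are studied in Section \ref{sec:6}. The two theorems are proved in Sections \ref{sec:7} and \ref{sec:8}. The last section contains an example.

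\section{Preliminaries}\label{sec:2}

Lie algebras are complex unless they carry the subscript $\R$. Since $L^2(G/H)\subset L^2(G/H^0)$, we assume that $H$ and $\bH$ are connected, and put $\bX=\bG/\bH$. Fix a Cartan involution $\theta$ of $G$ with fixed group $K$. We identify $\g$ with $\g^*$ by the trace form of a faithful representation defined over $\R$, and put $\q=\h^\perp$.

Let $\ft_{\mathbb Z}$ be the character lattice of the abstract Cartan group, $\ft$ its real span, $W$ the Weyl group, and $\rho$ half the sum of the positive roots. The space $\ft$ is Euclidean, and $\ip{\cdot,\cdot}$ is extended bilinearly to $\ft_\C$. We write $[\zeta]$ for the image of $\zeta$ in $\ft_\C/W$, and identify the center $\Z$ of the enveloping algebra $\U$ of $\g$ with $\C[\ft_\C]^W$. Let $\fm_\zeta\subset\Z$ be the maximal ideal of $[\zeta]$, let $V_\mu$ be the irreducible $\bG$-module with extremal weight $\mu$, and let $\B$ be the flag variety.

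Let $\fa\subset\ft$ be the span of the dominant $\mu$ with $V_\mu^{\bH}\neq0$. The roots orthogonal to $\fa$ define the Levi subalgebra $\fl_X$. Let $n_X$ be the number of its positive roots, $\rho_X$ half their sum, and $m=|\rho_X|$. The following facts are due to Knop \cite{Kn1,Kn2}. The second one also uses Vinberg's theorem that modality equals complexity \cite{Vi}.
\begin{itemize}
\item[(K1)] One has $\overline{\bG\cdot\q}=\overline{\bG\cdot\fa_\C}$. A generic $x\in\q$ is semisimple, its centralizer $\g^x$ is conjugate to $\fl_X$, and $[\g^x,\g^x]\subset\h$.
\item[(K2)] The union of the conormal bundles of the $\bH$-orbits in $\B$ has dimension $\dim\q+n_X-\dim\fa$.
\end{itemize}

A \emph{datum} consists of a real parabolic subgroup $P=MN$ with $\theta$-stable $M$, and a $\theta$-stable parabolic subalgebra $\fl+\mathfrak u$ of $\fm$ with Levi subgroup $L$, such that $\fl$ is conjugate to $\fl_X$. There are finitely many data up to conjugacy. Let $\mathcal R^j$ be the functors of cohomological induction from $L$ to $M$, normalized as in \cite{KV}, and let $\mathcal R$ be the one of degree $\dim(\mathfrak u\cap\mathfrak k)$. For a character $\chi$ of $L$ put
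\[
I(\chi)=\Ind_P^G\mathcal R(\chi),\qquad \lambda(\chi)=d\chi+\rho(\mathfrak u)=\lambda_c+\lambda_s,\qquad \theta\lambda_c=\lambda_c,\quad\theta\lambda_s=-\lambda_s .
\]
The infinitesimal character of $I(\chi)$ is $\lambda(\chi)+\rho(\fl)$. We call $\chi$ \emph{weakly fair} if $\lambda_s$ is central in $\fm$ and $\ip{\lambda_c,\alpha}\geq0$ for all roots $\alpha$ of $\mathfrak u$. In this case the other $\mathcal R^j(\chi)$ vanish, and $I(\chi)$ is unitary if $\chi$ is \cite{Vo}, \cite[Chapter XII]{KV}. From \cite[Theorem 1.5]{HO} we take the following.
\begin{itemize}
\item[(HO)] Let $d_0$ be sufficiently large. Call $\zeta$ \emph{very regular} if at most $n_X$ positive roots satisfy $|\ip{\zeta,\check\alpha}|<d_0$. Every $\pi\in\supp L^2(X)$ with very regular infinitesimal character equals $I(\chi)$, where $\chi$ is unitary and in the good range, and $M$ is the centralizer of $\lambda_s$.
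\end{itemize}

Finally we need two consequences of the Langlands classification, see \cite[Chapters XIV--XVI]{Kna}. There are a finite group $\Theta\supset W$ of isometries of $\ft_{\mathbb Z}$, an even integer $N_0$ and a constant $C$ with the following properties. Let $\zeta=x+iy$ represent the infinitesimal character of an irreducible unitary representation $\pi$.
\begin{itemize}
\item[(U1)] Some $\vartheta\in\Theta$ satisfies $\vartheta x=x$ and $\vartheta y=-y$. In particular $x\perp y$.
\item[(U2)] There are $x_c\in N_0^{-1}\ft_{\mathbb Z}$ and $\vartheta'\in\Theta$ with $\vartheta'x_c=x_c$, $\vartheta'(\zeta-x_c)=x_c-\zeta$ and $|x-x_c|\leq C$. Moreover, $|x|\leq|\tau|+C$ for the highest weight $\tau$ of any $K$-type of $\pi$.
\end{itemize}
Here (U1) holds because $\pi$ is Hermitian. In (U2), $x_c$ is the discrete part of the Langlands parameter, and the bound on $x-x_c$ holds because the matrix coefficients are bounded.

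\section{A weight inequality}\label{sec:3}

Choose a maximal compact subgroup $U$ of the complex group $\bG$ which meets $\bH$ in a maximal compact subgroup, and put $\mathfrak e=i\operatorname{Lie}U$. For $\beta\in\h\cap\mathfrak e$, let $e_V(\beta)$ be the sum of the positive eigenvalues of $\beta$ on a module $V$, and put
\[
\delta(\beta)=e_\h(\beta)-\tfrac12e_\g(\beta).
\]
The first lemma is a variant of an argument of Paradan and Vergne \cite{PV}.

\begin{lemma}\label{lem:1}
One has $V_\mu^{\bH}\ne0$ for some positive multiple $\mu$ of $\rho-\rho_X$.
\end{lemma}

\begin{proof}
Take a point of the orbit $U\cdot\rho\subset\mathfrak e$ nearest to $\q$. Identify $\ft$ with its centralizer in $\mathfrak e$, so that this point is $\rho$. Write $\rho=\beta+\xi$ with $\beta\in\h$, $\xi\in\q$. As $\rho$ is a point of the orbit nearest to $\xi$, the element $\xi$ lies in $\ft$ and is dominant.

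The Hessian of $\frac12|\pr_\h|^2$ on the orbit at $\rho$ is the sum of $|\pr_\h|^2$ and the Hessian of $\ip{\cdot,\beta}$. The latter is negative definite on the sum of the root planes with $\alpha>0$ and $\ip{\alpha,\beta}>0$. So $\pr_\h$ is injective on this sum, and $e_\h(\beta)\geq\frac12e_\g(\beta)+\ip{\rho,\beta}$. This means $\delta(\beta)\geq|\beta|^2$.

Let $\rho^\xi$ be half the sum of the positive roots of $\g^\xi$, so that $\ip{\beta,\rho^\xi}=\ip{\rho,\rho^\xi}=|\rho^\xi|^2$. With $\q'=\q/[\h,\xi]$ we get
\[
2|\beta|^2\leq e_\h(\beta)-e_\q(\beta)=e_{\h^\xi}(\beta)-e_{\q'}(\beta)\leq e_{\g^\xi}(\beta)=2|\rho^\xi|^2\leq2|\beta|^2 .
\]
Equality holds throughout. Hence $\beta=\rho^\xi$, the algebra $\mathfrak s=[\g^\xi,\g^\xi]$ lies in $\h$, and $\mathfrak s$ acts trivially on $\q'$. In particular $\xi$ is rational. Since $\xi\perp\h$, the Kempf--Ness theorem gives $V_{n\xi}^{\bH}\neq0$ for some $n>0$. So $\xi\in\fa$ and $\g^\xi\supset\fl_X$. On the other hand $\bH\cdot\q^{\mathfrak s}$ is dense in $\q$, so by (K1) a conjugate of $\fl_X$ contains $\mathfrak s$. Therefore $\g^\xi=\fl_X$ and $\xi=\rho-\rho_X$.
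\end{proof}

Put $E=\rho+\fa_\C=\rho_X+\fa_\C$. An element of $\Z$ which vanishes on $E$ kills every $V_\mu$ with $V_\mu^{\bH}\neq0$. It therefore acts by zero on functions on $X$ and on the module $\cU=\U/\U\h$. For $\Lambda\in E$ we write
\[
\Lambda=\rho_X+\xi+iy\quad(\xi,y\in\fa),\qquad \kappa(\Lambda)=|\xi|=\big(|\Re\Lambda|^2-m^2\big)^{1/2}.
\]
The number $\kappa(\Lambda)$ depends only on $[\Lambda]$. For $m=0$, the next lemma is a theorem of Benoist and Kobayashi \cite{BK}.

\begin{lemma}\label{lem:2}
One has $2\delta(\beta)\leq|\beta|^2+m^2$ for all $\beta\in\h\cap\mathfrak e$.
\end{lemma}

\begin{proof}
Take $0\neq v\in V_\mu^{\bH}$ with $s\mu=\rho-\rho_X$, $s>0$. Consider $F(g)=\|gv\|^2$ on the symmetric space $U\backslash\bG$, with origin $o$. Differentiation along $\mathfrak e$ gives $\Delta F=4\ip{\mu,\mu+2\rho}F$ and $|\nabla F|\leq2|\mu|F$. Hence $u=F^{-s}$ satisfies
\[
\Delta u\leq4\big(|s\mu-\rho|^2-|\rho|^2\big)u=4(m^2-|\rho|^2)u .
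\]
By the parabolic maximum principle, the heat kernel $h_t$ at $o$ satisfies $\int h_tu\leq e^{4t(m^2-|\rho|^2)}u(o)$. By \cite{Ga},
\[
h_t(o\,e^Y)=(4\pi t)^{-\dim\mathfrak e/2}\,e^{-4t|\rho|^2-|Y|^2/4t}\prod_{\alpha>0}\frac{\ip{\alpha,Y}}{\sinh\ip{\alpha,Y}},\qquad Y\in\ft .
\]
Restrict the integral to the unit neighborhood of $o\,e^{4t\beta}(U\cap\bH)$. This set has volume at least $ce^{8te_\h(\beta)}$. On it $u\geq c>0$, because $u$ is $\bH$-invariant. Letting $t\to\infty$ gives
\[
-4|\rho|^2-4|\beta|^2-4e_\g(\beta)+8e_\h(\beta)\leq4(m^2-|\rho|^2).\qedhere
\]
\end{proof}

\section{Invariant vectors in translated modules}\label{sec:4}

\begin{definition}
A \emph{chain} from $[\Lambda]\in[E]$ consists of finite-dimensional $\bG$-modules $F_1,\dots,F_j$ and infinitesimal characters $[\Lambda]=[\Lambda_0],\dots,[\Lambda_j]$. Its functor $\Phi$ tensors with $F_1$, projects to the generalized infinitesimal character $[\Lambda_1]$, tensors with $F_2$, and so on. A \emph{path} is a sequence $\zeta_i\in W\Lambda_i$ such that $\zeta_i-\zeta_{i-1}$ is a weight of $F_i$. The chain is \emph{$\eps$-outward} if for every path the vector $\nu=\zeta_j-\zeta_0$ satisfies
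\[
|\nu|>1/\eps,\qquad \Re\ip{\zeta_0,\nu}>(\kappa(\Lambda)-\eps)|\nu|,
\]
and all weights of $F_j\otimes\dots\otimes F_1$ have length less than $(1+\eps)|\nu|$.
\end{definition}

\begin{proposition}\label{prop:1}
Let $V\neq0$ be a quotient of $\cU$ with infinitesimal character $[\Lambda]$, and assume $\kappa(\Lambda)>0$. For every $\eps>0$ there is an $\eps$-outward chain with $\Phi(V)^{\bH}\neq0$.
\end{proposition}

The proof needs some preparation. Let $\cO(\mu)$ be the line bundle on $\B$ with sections $V_\mu$ for dominant $\mu$. If $x\in\g$ fixes $y\in\B$, define $x_y\in\ft_\C$ by letting $x$ act on the fibre $\cO(\mu)_y$ by $\ip{\mu,x_y}$. Such pairs $(x,y)$ form the variety $\tilde\g\supset T^*\B$.

In this section we choose the representative $\Lambda$ so that $\lambda_0=\Re\Lambda$ is dominant. By \cite{BB}, the localization of $V$ has a simple quotient $\cN$, and $\Gamma(\cN)$ is a quotient of $V$. The twisted $\D$-module $\cN$ is generated by an $\bH$-invariant section $\eta$. For the resulting filtration, $\gr\cN=\cO_Z$, where $Z\subset T^*\B$ is a closed $\bH$-stable subscheme. The symbols $J_x$ of all $x\in\h$ vanish on $Z$.

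We recall the Kirwan--Ness stratification \cite{Kw}, \cite[Section 2]{HL}. Fix a rational, regular, dominant $\omega\in\ft$. For $z\in\tilde\g$, consider the rational cocharacters $\beta$ of $\bH$ for which $\lim_{t\to\infty}e^{t\beta}z=(x,y)$ exists. The \emph{instability} of $z$ is the maximum of $0$ and the numbers $\ip{\omega,\beta_y}/|\beta|$. It is upper semicontinuous. The variety $T^*\B$ is a finite union of smooth strata $S$, each with an optimal $\beta$ and with $b=\beta_y\in\ft$. We normalize them so that $\ip{\omega,b}=|b|^2$. The instability on $S$ is then $|b|$, and the boundary of $S$ has larger instability. The semistable stratum has $b=0$.

One has $S=\bH\times_{P_\beta}Y$. Here $P_\beta$ is the parabolic subgroup with non-positive $\beta$-weights, and $Y$ is the attracting set of the \emph{center} $S^0$. The center is the semistable locus for $\bH^\beta$ and the ample bundle $\cO(\omega-b)$ in a component of the fixed locus of $\beta$. We use two facts on cohomology, see \cite[Section 2]{Te} and \cite[Section 3]{HL}.
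\begin{itemize}
\item[(T1)] Let $\mathcal F$ be an equivariant coherent sheaf. Then $H_S^*(\mathcal F(\nu))^{\bH}=0$ as soon as $\ip{\nu,b}$ exceeds a constant depending on $\mathcal F$ and $S$.
\item[(T2)] Let $Z'\subset S$ be a closed invariant subscheme. Then $H^*(Z',\cO(\nu))^{\bH}$ vanishes if $\ip{\nu,b}>0$, and equals $H^*(Z'\cap S^0,\cO(\nu))^{\bH^\beta}$ if $\ip{\nu,b}=0$.
\end{itemize}
Both hold because $\beta$ has positive weights on the normal bundle of $S$, on the ideal of $S^0$ in $Y$, and on the dual of the nilradical of $P_\beta$.

\begin{lemma}\label{lem:3}
Every point of $Z$ has instability at least $m-|\omega-\lambda_0|$.
\end{lemma}

\begin{proof}
We may assume $m>0$. Let $\tilde\q\subset\tilde\g$ be the preimage of $\q$, and put $d=\dim\q+n_X$. By (K1), $(x,y)\mapsto x_y$ maps $\tilde\q$ to $W\fa_\C$. For given $y$ and $x_y$, the possible $x$ form an affine space over a conormal space, if there are any. So by (K2) the fibres have dimension at most $d-\dim\fa$. Hence $\dim\tilde\q\leq d$, and a component of dimension $d$ dominates some $w\fa_\C$. The fibre of $\tilde\q\to\q$ through its generic point then has dimension at most $n_X$, so this component dominates $\q$. Conversely, by (K1) an $\bH$-stable subvariety which dominates $\q$ has dimension $d$.

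Let $\widetilde\D$ be the universal sheaf of twisted differential operators on $\B$. It has center $A=\C[\ft_\C]$, graded ring $\cO_{\tilde\g}$ and global sections $\U\otimes_\Z A$. Let $A_\Lambda$ be the local ring at $\Lambda$. The functor $\Gamma$ is exact on modules $\mathcal F$ over $\widetilde\D\otimes_AA_\Lambda$, by the argument of \cite{BB}. Indeed, for dominant $\mu$ the Casimir element splits $\mathcal F\to\mathcal F(\mu)\otimes V_\mu^*$, because $2\ip{\cdot,\gamma}+|\gamma|^2$ is a unit in $A_\Lambda$ for every non-zero sum $\gamma$ of positive roots.

Put $\cM=\widetilde\D/\widetilde\D\h$, and let $\mathcal T$ be its largest submodule with characteristic variety of dimension less than $d$. This variety does not dominate $\q$, so $\Gamma(\mathcal T)$ has Gelfand--Kirillov dimension less than $\dim\q$. Now $\Gamma(\mathcal T)\otimes_AA_\Lambda$ embeds in $\cU\otimes_\Z A_\Lambda$. Since $A_\Lambda$ is flat over $\Z$, the latter is a filtered colimit of modules $\cU^k$. Since $\gr\cU=\C[\q]$ is a domain, all its non-zero cyclic submodules have dimension $\dim\q$. Thus $\Gamma(\mathcal T)\otimes_AA_\Lambda=0$. As $\cN$ is simple and $\Gamma(\cN)\neq0$, the image of $\mathcal T$ in $\cN$ is zero.

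Let $\mathfrak p_w\subset A$ be the ideal of $wE$. Some product $\mathfrak p_{w_1}\cdots\mathfrak p_{w_k}$ kills $\cM/\mathcal T$. Filter this module by the kernels of the partial products. Each graded piece is killed by some $\mathfrak p_w$ and embeds in a sum of copies of $\cM/\mathcal T$. By Gabber's equidimensionality theorem \cite[Appendix IV]{Bj}, all components of its characteristic variety have dimension $d$.

The module $\cN$ is a quotient of one of these pieces, and then $\Lambda\in wE$. Let $(x,y)$ be a generic point of a component for this piece. Then $x$ is generic in $\q$, and $x_y$ is generic in $w\fa_\C$. By (K1) there is a rational cocharacter $\beta$ in $[\g^x,\g^x]\subset\h$ which fixes $(x,y)$ and has $\beta_y=w\rho_X$. Since $\ip{\lambda_0,w\rho_X}=m^2$, the instability of $(x,y)$ is at least $m-|\omega-\lambda_0|$. The lemma follows by semicontinuity.
\end{proof}

\begin{lemma}\label{lem:4}
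Let $S$ be a stratum of minimal instability among those meeting $Z$. Then $\ip{\lambda_0,b}\leq\delta(\beta)$. If equality holds, then near $S$ the scheme $Z$ is contained in $S$.
\end{lemma}

\begin{proof}
We may assume $\beta\neq0$. Let $z_0\in Z\cap S^0$, let $R$ be the completed local ring of $T^*\B$ at $z_0$, and let $I\subset R$ be the ideal of $Z$. Weights will refer to the derivation $\{J_\beta,\cdot\}$.

On a big cell centered at the base point of $z_0$, with linear action of $\beta$, the twisted differential operators form a Weyl algebra. Let an operator which kills $\eta$ have Weyl symbol $p_k+p_{k-1}+\cdots$, and put $\sigma(p_k)=p_{k-1}$ mod $I$. This is well defined. By continuity it gives a linear map $\sigma:I\to R/I$ with
\begin{equation}\label{eq:1}
\sigma(gf)=g\sigma(f)+\tfrac12\{g,f\},\qquad\sigma(J_\beta)=\ip{\Lambda,b}.
\end{equation}

The positive weight part $\h^+$ of $\h$ acts freely at $z_0$. Choose a $\beta$-stable formal slice to this action, with ideal $\mathfrak n$. The ring $R'$ of $\h^+$-invariants maps isomorphically to $R/\mathfrak n$, and every $\h^+$-stable ideal is generated by invariants. Put $I'=I\cap R'$. Let $h_1,\dots,h_k$ be the functions $J_x$ for a weight basis of $\h^+$. Let $h_{k+1},\dots,h_l\in R'$ be weight vectors which generate the ideal of $S$ minimally. The weight $w_i$ of $h_i$ is positive for $i\le k$ and negative for $i>k$. The positive weights on the tangent space at $z_0$ add up to $e_\g(\beta)$. Hence
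\[
\sum w_i=e_\h(\beta)-\big(e_\g(\beta)-e_\h(\beta)\big)=2\delta(\beta).
\]
The $h_i$ have independent differentials. All $\{h_i,h_j\}$ vanish at $z_0$, either by weight or because $S$ is invariant.

The function $J_\beta$ vanishes on $Y$. Since $\Ad(\exp\h^+)\beta\subset\beta+\h^+$, it vanishes on the zero set of $h_1,\dots,h_k$ in $\exp(\h^+)Y$. So $J_\beta=\sum g_ih_i$, where $g_i$ has weight $-w_i$. Elements of negative weight lie in $\mathfrak n+(h_{k+1},\dots,h_l)$, so we can arrange that $g_1,\dots,g_k\in\mathfrak n$. Linearizing $\{J_\beta,h_i\}=w_ih_i$ at $z_0$ gives $\{g_i,h_i\}(z_0)=w_i$.

By minimality of $S$, the elements $h_{k+1},\dots,h_l$ are nilpotent in $R'/I'$. So this ring has a least weight $a\leq0$. Let $v\in R'\setminus I'$ have weight $a$. Then $h_iv\in I$ for all $i$. Compute $\sigma(vJ_\beta)=\sum\sigma(g_i\cdot h_iv)$ with \eqref{eq:1}, and use $\sum h_i\{g_i,v\}=av-\sum g_i\{h_i,v\}$. This yields
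\[
\Big(\ip{\Lambda,b}-a-\tfrac12\sum\{g_i,h_i\}\Big)v\equiv\sum g_iv_i\mod I,
\]
where $v_i$ may be taken of weight $a+w_i$. The right side vanishes in $R/(I+\mathfrak n)=R'/I'$, since $g_i\in\mathfrak n$ for $i\leq k$ and $a+w_i<a$ for $i>k$. So the bracket is not a unit, and $\ip{\Lambda,b}-\delta(\beta)=a\leq0$.

If $a=0$, then $h_{k+1},\dots,h_l\in I$. This holds at all points of $Z\cap S^0$, and every non-empty closed invariant subset of $S$ meets $S^0$. The second assertion follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:1}]
We first show that equality holds in Lemma \ref{lem:4} when $\omega$ is close to $\lambda_0$. The weights of $\g$ cut the cocharacter space of a maximal torus of $\bH$ into finitely many relatively open cones. On the closure of each, $\delta$ is linear. Take the cone containing $\beta$, and embed its span in $\ft$ by $\gamma\mapsto\gamma_y$. There are finitely many such embedded cones, independent of $\omega$. By optimality, $b$ is the orthogonal projection of $\omega$ to the span. Let $b_0$ be the projection of $\lambda_0$, and let $\ell$ be the linear function on the span which equals $\delta-\ip{\lambda_0,\cdot}$ on the cone.

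For $\omega$ close to $\lambda_0$, finiteness and Lemmas \ref{lem:3} and \ref{lem:4} show that $b_0$ lies in the closed cone, $|b_0|\geq m$ and $\ell(b_0)\geq0$. By Lemma \ref{lem:2}, on the closed cone
\[
2\ell(\gamma)\leq m^2-|b_0|^2+|\gamma-b_0|^2 .
\]
Hence $|b_0|=m$ and $\ell(b_0)=0$. Taking $\gamma=b_0+t(b-b_0)$ with $t\downarrow0$ gives $\ell(b)\leq0$. So equality holds.

Fix such an $\omega$, generic in the sense that its projections to different spans have different lengths. Then all strata of minimal instability meeting $Z$ have the same $b$. Put $\xi=\omega-b$. Its length is as close to $\kappa(\Lambda)$ as we wish, because $|b_0|=m$. Put $\mu=j\omega$ and $\nu=n\xi$ for sufficiently divisible integers $n\gg j\gg0$. We take the chain
\[
F_1=V_\mu,\quad\Lambda_1=\Lambda+\mu,\qquad F_2=V_{\nu-\mu},\quad\Lambda_2=\Lambda+\nu .
\]

Consider a path, conjugated so that $\zeta_1=\Lambda+\mu$. Since $\lambda_0$ and $\mu$ are dominant, $|\zeta_1-\zeta_0|\leq|\mu|$ forces $\zeta_0=\Lambda$. Write $\zeta_2=w(\Lambda+\nu)=\Lambda+\nu'$. The inequality $|\nu'-\mu|\leq|\nu-\mu|$ says that $\ip{w(\lambda_0+\nu),\lambda_0+\mu}\geq\ip{\lambda_0+\nu,\lambda_0+\mu}$. For $n\gg j\gg0$ it implies
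\begin{equation}\label{eq:2}
\ip{w\xi,\omega}\geq\ip{\xi,\omega}=|\xi|^2 .
\end{equation}
As $\nu'=nw\xi+O(1)$, the chain is $\eps$-outward if $\omega$ is close to $\lambda_0$ and $n$ is large.

Next we compute $H^*(Z,\cO(\nu'))^{\bH}$. For a stratum with vector $b'$ meeting $Z$ we have $|\omega-b'|\leq|\xi|$. By \eqref{eq:2},
\[
\ip{w\xi,b'}\geq|\xi|^2-\ip{w\xi,\omega-b'} .
\]
This is positive unless $b'=b$ and $w\xi=\xi$. By (T1), for large $n$ the invariant cohomology vanishes if $w\xi\neq\xi$. Otherwise it comes from the minimal strata alone, and there (T2) applies by Lemma \ref{lem:4}.

Suppose $w\xi=\xi$. Then $\nu'=\nu+\gamma$ with $\gamma=w\Lambda-\Lambda\perp\xi$, and $|\nu'-\mu|\leq|\nu-\mu|$ gives $2\ip{\mu,\gamma}\geq|\gamma|^2$. If $\gamma\neq0$, then $\ip{\nu',b}=\ip{\gamma,\omega}>0$, and there are no invariants. If $\gamma=0$, then $\ip{\nu,b}=0$, and we obtain the cohomology of a high power of an ample bundle on the quotients $(Z\cap S^0)/\!/\bH^\beta$. By Serre's theorem it is non-zero and concentrated in degree $0$.

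These conclusions pass from $\gr\cN$ to $\cN$. The sheaf $F_2\otimes\cN(\mu)$ is filtered by the sheaves $\cN(\nu')$ with $\nu'-\mu$ a weight of $F_2$. It follows that the $[\Lambda_2]$-component of $F_2\otimes\Gamma(\cN(\mu))$ has a non-zero invariant. Finally $\Gamma(\cN(\mu))$ is simple, because $\Lambda+\mu$ is regular and dominant. It is therefore a quotient of $F_1\otimes V$. Since $\bH$ is reductive, $\Phi(V)^{\bH}\neq0$.
\end{proof}

\section{Shift operators}\label{sec:5}

Let $\D=\C[\bX]\,\U$ be the ring of algebraic differential operators on $\bX$. It is simple, because $\bX$ is smooth, irreducible and affine. We call $\nu\in\fa$ a \emph{shift} of $D\in\D$ if, for some dominant $\mu$ and $\mu+\nu$, the operator $D$ has a non-zero component from the $V_\mu$-isotypic part of $\C[\bX]$ to the $V_{\mu+\nu}$-isotypic part. The shifts are among the weights of the finite-dimensional $\bG$-module generated by $D$. Let $\Z\otimes\Z$ act on $\D$ by left and right multiplication. As $\D$ acts faithfully on $\C[\bX]$,
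\begin{equation}\label{eq:3}
k\cdot D=0\quad\text{if }k(\zeta+\nu,\zeta)=0\text{ for all }\zeta\in E\text{ and all shifts }\nu\text{ of }D .
\end{equation}
So if $f$ is a vector with infinitesimal character $[\Lambda]$ in any $\D$-module, then $\Z Df$ is finite-dimensional. Its generalized eigenvalues are among the $[\zeta+\nu]$, where $\zeta\in W\Lambda\cap E$ and $\nu$ is a shift.

\begin{proposition}\label{prop:2}
Let $\cV$ be a $\D$-module, let $0\neq f\in\cV$ have infinitesimal character $[\Lambda]$, and let $p\in\Z$ be non-zero on $E$. For $k=1,2,\dots$ there is a chain from $[\Lambda]$, with functor $\Phi_k$, tensor product $F^{(k)}$ and end $[\Lambda'_k]$, and an equivariant map $T_k:F^{(k)}\to\D$, with the following properties.
\begin{itemize}
\item[(a)] One has $p(\Lambda_k')\neq0$. If $\kappa(\Lambda)>0$, the chain is $1/k$-outward.
\item[(b)] For every $\g$-submodule $V\subset\cV$ with infinitesimal character $[\Lambda]$, the map $F^{(k)}\otimes V\to\cV$ factors through $\Phi_k(V)$. The space $T_k(F^{(k)})f$ is non-zero and has infinitesimal character $[\Lambda'_k]$.
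\item[(c)] Every shift of an operator in $T_k(F^{(k)})$ equals $\zeta_j-\zeta_0$ for a path with $\zeta_0\in E$.
\end{itemize}
\end{proposition}

\begin{proof}
Let $F=F_j\otimes\dots\otimes F_1$. The algebra $\Z^{\otimes(j+1)}$ acts on $F\otimes\cV$ through the partial tensor products, by elements of $(\operatorname{End}F\otimes\U)^{\bG}$. It therefore acts by composition on equivariant maps $T:F\to\D$.

Assume first $\kappa(\Lambda)>0$. Let $J$ be the largest $\bG$-stable left ideal of $\D$ which kills $f$. It contains $\fm_\Lambda$, and $J\U\subset J$. The equivariant $\C[\bX]$-module $\D/J$ has a non-zero fibre $V'$ at the origin. Right multiplication by $\U$ and the antipode make $V'$ a quotient of $\cU$ with infinitesimal character $[-\Lambda]$. Frobenius reciprocity gives $\Hom_{\bG}(F,\D/J)=(F^*\otimes V')^{\bH}$, and the actions of $\Z^{\otimes(j+1)}$ correspond under the antipode. Apply Proposition \ref{prop:1} to $V'$, dualize the chain, and lift to $\D$. We obtain an $\eps$-outward chain and a map $T$ which is non-zero on $\Phi(\U f)$. Let $f_1\neq0$ be a $\Z$-eigenvector in the image. If $\kappa(\Lambda)=0$, we take the empty chain and $f_1=f$.

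By simplicity, $1=\sum A_ip^{|W|}B_i$ in $\D$. Let $F'$ be the $\bG$-module generated by the $B_i$. If $f_1$ has infinitesimal character $[\zeta]$, then $F'\otimes\U f_1$ is killed by $\prod(z-z(\zeta+\nu))$ for every $z\in\Z$, where $\nu$ runs over the distinct weights of $F'$ \cite{BG}. At most $|W|$ weights give the same $[\zeta+\nu]$. So $(z-z(\Lambda'))^{|W|}$ kills the $[\Lambda']$-component, first for generic $z$ and then for all $z$. Therefore some $B_if_1$ has a non-zero component at a point $[\Lambda']$ with $p(\Lambda')\neq0$. Append $F'$ and $[\Lambda']$ to the chain, and extend $T$ accordingly. Since $F'$ does not depend on $\eps$, (a) holds for small $\eps$.

The joint eigenvalues of $\Z^{\otimes(j+1)}$ on $F\otimes\C[\bX]$ lie on the closed sets
\[
\big\{([\zeta],[\zeta+\nu_1],\dots,[\zeta+\nu_1+\dots+\nu_j]):\zeta\in E\big\},\qquad\nu_i\text{ a weight of }F_i,
\]
where $\nu_1+\dots+\nu_j$ is the corresponding shift. Choose an element of $\Z^{\otimes(j+1)}$ which vanishes on those sets not containing $([\Lambda_0],\dots,[\Lambda_j])$, and which induces the projection $F\otimes V\to\Phi(V)$ for all $V$ as in (b). Compose $T$ with it. This gives (c) and the first part of (b). The second part follows after multiplying on the left by a suitable element of $\Z$.
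\end{proof}

After passing to a subsequence, there are a representative $\Lambda=\rho_X+\xi+iy\in E$ and shifts $\nu_k$ with $\Lambda'_k=\Lambda+\nu_k$. We call $(\Lambda,\nu_k,T_k)$ an \emph{outward sequence} for $f$. If $\xi\ne0$, then $|\nu_k|\to\infty$, and the direction of $\nu_k$ tends to that of $\xi$. By (a) and (c), every other shift is related in the same way to some representative $\rho_X+\xi_1+iy_1\in W\Lambda\cap E$.

\section{Spectral measures}\label{sec:6}

Decompose $L^2(X)=\int\cH_\Lambda\,d\Lambda$ according to infinitesimal characters, where $d\Lambda$ is a measure on $[E]$. Each $\cH_\Lambda$ is a finite sum of isotypic unitary representations. The \emph{spectrum} of $\phi\in L^2(X)$ is the support of $\|\phi_\Lambda\|^2d\Lambda$. If $\phi$ is $K$-finite, then $\Re\Lambda$ is bounded on its spectrum, by (U2).

Let $\cS$ be the space of $K$-finite smooth functions $\phi$ with $\D\phi\subset L^2(X)$, and let $\Omega$ be the Casimir element. On each $K$-type, $e^{s\Omega}$ is a multiple of convolution with the heat kernel of $G$, which decays faster than any exponential \cite{Ne}. So for $\phi\in\cS$ we have $e^{s\Omega}\phi\in\cS$, and $De^{s\Omega}\phi\to D\phi$ in $L^2(X)$ as $s\downarrow0$, for all $D\in\D$.

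Fix a $(\D,K)$-submodule $\cS_0\subset\cS$ of countable dimension which is dense in $L^2(X)$. For almost every $[\Lambda]$ we embed $\cH_\Lambda$ in the $\D$-module of antilinear forms on $\cS_0$, by $f(\psi)=\ip{f,\psi_\Lambda}$.

Let $D\in\D$ and $Y\in\ft$. Define $P,R\in\Z[u]$ by
\[
P(u,\zeta)=\prod_{w\in W}(u-\ip{w\zeta,Y}),\qquad R(u,\zeta)=\prod_\nu P(u,\zeta+\nu),
\]
where $\nu$ runs over a finite $W$-stable set containing the shifts of $D$. By \eqref{eq:3}, applied to $k(\zeta',\zeta)=\prod_\nu(P(u,\zeta')-P(u,\zeta+\nu))$, there is $Q=\sum Q_ju^j\in\Z D\Z[u]$ with $PQ=DR$. For $K$-finite $\phi\in L^2(X)$ and $\psi\in\cS_0$ put
\[
\varrho_\Lambda(u)=\big(P(u)^{-1}D\phi_\Lambda\big)(\psi)=R(u,\Lambda)^{-1}\sum u^j\ip{\phi_\Lambda,(Q_j^*\psi)_\Lambda}.
\]
The poles of this rational function are among the numbers
\begin{equation}\label{eq:4}
\ip{w(\zeta+\nu),Y},\qquad w\in W,\quad\zeta\in W\Lambda\cap E,\quad\nu\text{ a shift of }D .
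\end{equation}
Suppose there is no pole within distance $\eps\leq1$ of $u$. Apply the maximum principle on a circle around $u$ whose distance from the zeros of $R$ is comparable to $\eps$. This gives
\begin{equation}\label{eq:5}
|\varrho_\Lambda(u)|\leq C\eps^{-N}(1+|u|)^N\|\phi_\Lambda\|\sum\|(Q_j^*\psi)_\Lambda\| .
\end{equation}

\begin{lemma}\label{lem:5}
Let $\Res$ denote the sum of all residues in $u$. For $\phi\in\cS$ and $t\geq0$,
\begin{equation}\label{eq:6}
\int\Res\frac{e^{tu}}{P(u,\Lambda)}\,\ip{(D\phi)_\Lambda,\psi_\Lambda}\,d\Lambda=\int\Res e^{tu}\varrho_\Lambda(u)\,d\Lambda .
\end{equation}
\end{lemma}

\begin{proof}
With $u^n$ in place of $e^{tu}$, this follows for all $\phi,\psi\in\cS$ from the identity $P^{-1}D=QR^{-1}$ in $\D[[u^{-1}]]$. If $\phi,\psi$ are replaced by $e^{s\Omega}\phi$, $e^{s\Omega}\psi$, the integrands have Gaussian decay, and we may sum over $n$. Now let $s\downarrow0$. Both sides converge, because the real parts of the zeros of $P$ and $R$ are bounded.
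\end{proof}

The next lemma says that an outward translate of $\phi_\Lambda$ depends only on the part of the spectrum which lies far out in the same direction.

\begin{lemma}\label{lem:6}
Let $0\neq\xi_0\in\fa$, $Y=\xi_0/|\xi_0|$ and $\eps>0$. There is $\eta>0$ such that the following holds for almost every $[\Lambda]$. Let $\phi\in\cS_0$ have spectrum in $\{\kappa\leq|\xi_0|\}$, and let $(\Lambda,\nu_k,T_k)$ be an outward sequence for $\phi_\Lambda$ with $|\xi-\xi_0|<\eta$. Then for large $k$, the forms in $T_k(F^{(k)})\phi_\Lambda$ vanish on every $\psi\in\cS_0$ whose spectrum avoids
\[
\mathcal C_k=\{[\zeta]:\Re\ip{\zeta,Y}>(1-\eps)|\nu_k|\}.
\]
\end{lemma}

\begin{proof}
Consider a finite set of shifts and a rational number $c$. Call this pair admissible if, for all unitary infinitesimal characters with $\kappa\leq|\xi_0|$, the numbers \eqref{eq:4} with real part greater than $c$ are real. Let the shifts of $D$ lie in such a set, and let the spectrum of $\psi$ avoid $\{[\zeta]:\Re\ip{\zeta,Y}>c\}$. We claim that for almost every $[\Lambda]$, the function $\varrho_\Lambda$ has no pole in $\Re u>c$.

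The Laplace transform of \eqref{eq:6} reads
\[
\int P(u,\Lambda)^{-1}\ip{(D\phi)_\Lambda,\psi_\Lambda}\,d\Lambda=\int\varrho_\Lambda(u)\,d\Lambda,\qquad\Re u\gg0 .
\]
The left side is holomorphic for $\Re u>c$. By \eqref{eq:5}, the right side is holomorphic there outside a real segment. Let $g$ be a test function on this half-plane such that $\bar\partial g$ vanishes to infinite order on $\R$. By \eqref{eq:5} and Fubini's theorem, the function $\Lambda\mapsto\int_\C\varrho_\Lambda\,\bar\partial g$ is integrable and has integral zero. The same holds with $ze^{s\Omega}\phi$ in place of $\phi$, for $z\in\Z$ and $s>0$. By the Stone--Weierstrass theorem, the multipliers $ze^{s\Omega}$ span a dense space of continuous functions vanishing at infinity on the spectrum of $\phi$. So $\int_\C\varrho_\Lambda\,\bar\partial g=0$ almost everywhere, and the claim follows by using countably many $g$. By linearity and countability, one null set serves for all admissible pairs and all $D,\phi,\psi$.

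Now consider the shifts $\nu$ of $T_k(F^{(k)})$, and put $c_1=\max_{w,\nu}\ip{w\nu,Y}$. Fix a small $\eta'>0$, then a much smaller $\eta$, then a large $k$. Choose $c$ with $\eta'<c_1+|\xi_0|-c<2\eta'$. Then $c>(1-\eps)|\nu_k|$. All shifts have length $|\nu_k|+O(1)$. So if $\ip{w\nu,Y}\geq c_1-O(1)$, the direction of $w\nu\in w\fa$ is close to $Y$. This forces $Y\in w\fa$, and hence $Y\perp w\rho_X$.

Suppose $\Re\ip{w(\zeta+\nu),Y}>c$, where $\zeta=\rho_X+\xi_2+iy_2$ is unitary and $|\xi_2|\leq|\xi_0|$. By what we just saw, $\ip{w\xi_2,Y}>|\xi_0|-2\eta'$, so $w\xi_2$ is close to $\xi_0$. The element $\vartheta$ given by (U1) for $w\zeta$ fixes a point close to $w\rho_X+\xi_0$. As $\Theta$ is finite, it fixes $w\rho_X+\xi_0$ itself. Therefore $wy_2\perp\xi_0$, and our pair is admissible.

Finally let $w,\nu$ attain the maximum $c_1$. There is $\zeta=\rho_X+\xi_1+iy_1\in W\Lambda$ with $[\zeta+\nu]=[\Lambda'_k]$ and $\xi_1$ nearly parallel to $\nu$. Then $\ip{w\xi_1,Y}>|\xi_0|-\eta'$. So $P(u,\Lambda'_k)$ has a zero with real part greater than $c$. For $D\in T_k(F^{(k)})$ we have $\varrho_\Lambda(u)=(D\phi_\Lambda)(\psi)/P(u,\Lambda_k')$. By the claim, $(D\phi_\Lambda)(\psi)=0$.
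\end{proof}

For $0\neq x\in\ft$ define $p_x\in\Z$ by $p_x(\zeta)=\prod_w(\ip{w\zeta,x}-|x|^2)$. By (U1), it vanishes on the unitary infinitesimal characters with real part $x$. It does not vanish at $\zeta$ if $|\Re\zeta|\leq|x|$ and $\Re\zeta\notin Wx$. Put $\cL=(N_0|\Theta|)^{-1}\ft_{\mathbb Z}$. For discrete series of real spherical spaces, a statement like the following was proved in \cite{KKOS1}.

\begin{proposition}\label{prop:3}
One has $\Re\Lambda\in\cL$ for almost every $[\Lambda]$ with $\cH_\Lambda\neq0$.
\end{proposition}

\begin{proof}
Suppose that for some $\phi\in\cS_0$ the set where $\phi_\Lambda\neq0$ and $\Re\Lambda\notin\cL$ has positive measure. Let $\kappa_0$ be the essential supremum of $\kappa$ on it. Then $\kappa_0>0$, since $\rho_X\in\cL$. After multiplying $\phi$ by finitely many $p_x$, we may assume that its spectrum lies in $\{\kappa\leq\kappa_0\}$. The sphere of radius $\kappa_0$ in $\fa$ is compact. So it suffices to show, for $|\xi_0|=\kappa_0$ and small $\eps,\eta$, that $\xi\in\cL$ in the situation of Lemma \ref{lem:6}.

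Let $\pr$ be the average over the stabilizer of $\xi_0$ in $\Theta$. The $K$-types of $T_k(F^{(k)})\phi_\Lambda$ have length at most $(1+o(1))|\nu_k|$. Let $\zeta$ belong to a unitary representation with such a $K$-type, and suppose $\Re\ip{\zeta,Y}>(1-\eps)|\nu_k|$. By (U2), the direction of $x_c$ is close to $Y$. So $\vartheta'$ fixes $\xi_0$, and $\pr\zeta=\pr x_c\in\cL$. Thus on these $K$-types, the spectrum in $\mathcal C_k$ lies in finitely many algebraic sets $\{[\zeta]:\pr\zeta=l\}$, with $l\in\cL$ and $\ip{l,Y}>(1-\eps)|\nu_k|$.

By Lemma \ref{lem:6}, every element of $\Z$ vanishing on these sets kills $T_k(F^{(k)})\phi_\Lambda$. So $\pr(w\Lambda_k')$ is such an $l$, for some $w\in W$. Both $\nu_k$ and $w\nu_k$ are then nearly parallel to $Y$, so $w$ fixes $\xi_0$. Hence $\pr\Lambda_k'\in\cL$, and therefore $\pr\xi\in\cL$. This lattice point is within $\eta$ of $\xi_0$, so for small $\eta$ it equals $\xi_0$. As $|\xi|\leq|\xi_0|$, we get $\xi=\xi_0\in\cL$.
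\end{proof}

We now describe the spectrum outside a hypersurface. A \emph{family} is a collection $I(\chi e^z)$, $z\in\fb_\C$. Here $\chi$ is unitary, in the good range and has $\lambda_s=0$, and $\fb$ is a subspace of the split center of $\fm_\R$. The family is \emph{complete} if all its unitary members, those with $z\in i\fb$, are weakly contained in $L^2(X)$.

\begin{proposition}\label{prop:4}
There are an element $p\in\Z$, non-zero on $E$, and a set of complete families, finitely many below each bound on $|\lambda_c|$, with the following property. For almost every $[\Lambda]$ with $p(\Lambda)\neq0$, each irreducible subrepresentation of $\cH_\Lambda$ is a unitary member of one of these families.
\end{proposition}

\begin{proof}
We shall replace $p$ by a multiple finitely many times, independently of all test functions. Let $W_E$ be the group of transformations of $E$ induced by its stabilizer in $W$. Lift $d\Lambda$ to a measure $d\zeta$ on $E$ by summing over the fibres.

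\emph{Step 1: a contour shift.} Let $D\in\D$, and let $\mathsf S$ be a finite $W_E$-stable subset of $\fa$ containing its shifts. The map $(\nu,\zeta)\mapsto([\zeta+\nu],[\zeta])$ on $(\mathsf S\times E)/W_E$ is finite and birational onto its image. Let $\zeta$ lie outside a suitable hypersurface, and let $f$ have infinitesimal character $[\zeta]$. By \eqref{eq:3}, $Df=\sum_\nu D_\nu(\zeta)f$, where $D_\nu(\zeta)f$ has infinitesimal character $[\zeta+\nu]$. The operator $D_\nu(\zeta)\in\C[\Omega]D$ is given by Lagrange interpolation, and is rational in $\zeta$. There is a similar decomposition for right modules.

For $k\in\Z\otimes\Z$, we expand $\ip{(k\cdot D)\phi,\psi}$ once over the spectrum of $\phi$ and once over that of $\psi$. If $k$ is divisible by $p\otimes p$, we obtain, up to the factor $|W_E|$,
\[
\sum_\nu\int k(\zeta+\nu,\zeta)\,d\mathsf n_\nu(\zeta)=\sum_\nu\int k(\zeta,\zeta-\nu)\,d\mathsf n'_\nu(\zeta),\qquad d\mathsf n_\nu=(D_\nu(\zeta)\phi_\zeta)(\psi)\,d\zeta .
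\]
Here $\mathsf n_\nu'$ is defined in the same way from the linear form $\phi\mapsto\ip{\phi_\zeta,\psi_\zeta}$, and is carried by the spectrum of $\psi$. Both systems of measures are $W_E$-invariant on $\mathsf S\times E$. By birationality, every invariant polynomial on $\mathsf S\times E$ which is divisible by a suitable $p$ comes from such a $k$. Hence, for each $\nu$ and every polynomial $h$ on $E$,
\begin{equation}\label{eq:7}
\int(hp)(\zeta)\,d\mathsf n_\nu(\zeta)=\int(hp)(\zeta-\nu)\,d\mathsf n'_\nu(\zeta).
\end{equation}
As in Lemma \ref{lem:5}, we may replace $h$ by $h\,e^{\ip{\cdot,Y}}$ with $Y\in\ft$.

\emph{Step 2: shifts in all directions.} Let $t\in\fa$ be a unit vector. The algebra $\D$ is defined over a countable field. Choose $\zeta\in E$ generic over this field, with $\Re\zeta-\rho_X$ close to $t$. The module $\D/\D\fm_\zeta$ is generated by the elements $D_\nu(\zeta)$ with $\ip{\nu,t}>0$. Otherwise Proposition \ref{prop:2} would fail for the class of $1$ in the quotient by them. So we can write
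\begin{equation}\label{eq:8}
1\equiv\sum c_i(\zeta)A_iD_{i,\nu_i}(\zeta)\mod\D\fm_\zeta,\qquad\ip{\nu_i,t}>0,
\end{equation}
with $A_i,D_i$ defined over the countable field. This amounts to a linear system with coefficients rational in $\zeta$. So the $c_i$ may be taken rational, and \eqref{eq:8} then holds for all $\zeta$ outside a hypersurface. Finitely many such identities serve for all unit vectors $t$, with $\ip{\nu_i,t}\geq c>0$ and $|\nu_i|\leq C_1$. We let $p$ absorb their denominators.

\emph{Step 3: analyticity.} Consider the subspaces $\fa\cap\ker(\vartheta+1)$, $\vartheta\in\Theta$, and their intersections. By (U1) and Proposition \ref{prop:3}, the lifted spectrum on a finite set of $K$-types lies in finitely many sets $A=x+i\fb$. Here $\fb$ is one of these subspaces, $x\in\cL$ and $x\perp\fb$. Let $A^\circ$ be the complement in $A$ of the sets $x+i\fb'$ with $\fb'\subsetneq\fb$.

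Let $p$ vanish on finitely many further hyperplanes of $E$. We can then arrange that every $A$ on which $p$ does not vanish identically contains very regular points, and satisfies
\begin{equation}\label{eq:9}
|\pr_{\fb'}x|>C_1\qquad\text{for all }\fb'\supsetneq\fb .
\end{equation}
Indeed, if $v$ is a root orthogonal to $\fb$, or a rational vector in $\fb'\cap\fb^\perp$, then $\ip{\cdot,v}$ is constant on $A$, with value in the discrete set $\ip{\cL,v}$.

Fix such an $A$ and a point of $A^\circ$. Consider the sets $A'-\nu$, where $A'=x'+i\fb'$ is in our finite collection and $\nu$ is $0$ or one of the $\nu_i$. If the complexification of $A'-\nu$ contains the point, it contains $A$. So there is a polynomial $h$, non-zero at the point, which vanishes on all $A'-\nu$ whose complexification does not contain $A$. On the remaining ones, $\fb'\supset\fb$ and $\Re\zeta=x-\pr_{\fb'}(x+\nu)$.

For $t\in\fb$, insert $h(\zeta)e^{\ip{\zeta,t}+s\ip{\zeta-x,x}}$ in \eqref{eq:7} and let $s\to+\infty$. By \eqref{eq:9}, only the sets with $\fb'=\fb$ contribute to the limit. So the Fourier transform of $hp\,\mathsf n_\nu|_A$ at $t$ is $O(e^{-\ip{\nu,t}})$. Combining this with \eqref{eq:8}, we find that the Fourier transform of $hp\ip{\phi_\zeta,\psi_\zeta}d\zeta|_A$ is $O(e^{-c|t|})$. This measure therefore has a real analytic density on $A$. In particular, Lebesgue null sets of $A^\circ\cap\{p\neq0\}$ are negligible. Note that $h$ depends only on the $K$-types of $\phi$ and $\psi$.

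\emph{Step 4: the families.} By (HO) there are finitely many families whose unitary members $I_j(y)$, $y\in\fb$, have infinitesimal character $x+iy$ and exhaust the constituents of $\cH_{x+iy}$ for almost all very regular points of $A$. Each $I_j(y)$ is irreducible for some $y$, hence for almost all $y$.

Let $\tau$ be a finite set of $K$-types, $\mathsf H_\tau$ the corresponding part of the Hecke algebra of $(\g,K)$, and $\psi\in\cS_0$ of types $\tau$. Let $\omega_y(a)$ be the density of $hp\ip{a\psi_\zeta,\psi_\zeta}d\zeta$ on $A$, for $a\in\mathsf H_\tau$. Given a set of indices $j$, consider the condition that $\omega_y$ is a linear combination of matrix coefficients of the $I_j(y)_\tau$. This is an equality of ranks of two analytic matrices. So it holds almost everywhere on $\fb$ or fails almost everywhere. It holds for the set of all indices. Take a minimal set for which it holds. Then for almost all $y$, the representations $I_j(y)$ in this set are exactly those in which $\psi_{x+iy}$ has a non-zero component. By continuity of induction these families are complete, and the proposition follows.
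\end{proof}

\section{The orbit correspondence}\label{sec:7}

We need two more lemmas. The first locates large parameters near the moment image.

\begin{lemma}\label{lem:7}
Let $\chi$ be unitary, weakly fair and in the good range, and let $I(\chi)$ be weakly contained in $L^2(X)$. Then $\lambda=\lambda(\chi)$ satisfies $\dist(\lambda,\Mo)\leq C(1+|\lambda|)^{1/2}$.
\end{lemma}

\begin{proof}
Let $Y_j$ be a basis of $\g_\R$, orthonormal for the inner product defined by $\theta$. For $\phi\in C^\infty(X)$, the form $Y\mapsto(Y\phi)(x)$ vanishes on the isotropy algebra of $x$. Hence
\[
\sum\|(Y_j-\lambda(Y_j))\phi\|^2\geq\dist(\lambda,\Mo)^2\|\phi\|^2
\]
for smooth vectors of $L^2(X)$. By weak containment, this holds for G{\aa}rding vectors of $I(\chi)$, and so for all its smooth vectors.

Put $n=1+|\lambda|$. The bottom layer $(K\cap M)$-type of $\mathcal R(\chi)$ has highest weight $\lambda_c+O(1)$. Let $v$ be a unit highest weight vector in it. Comparing the Casimir eigenvalues of $K\cap M$ and $M$ gives $\|(Y-\lambda(Y))v\|=O(n^{1/2})$ for $Y\in\fm_\R$. In the non-compact picture of $I(\chi)$, take $\phi(\exp Z)=g(n^{1/2}Z)v$, where $g$ is a fixed test function on the opposite nilradical. An element $Y\in\g_\R$ acts by a smooth vector field, a bounded function, and the $\fm$-component of $e^{-\operatorname{ad}Z}Y=Y+O(n^{-1/2})$. So $\|(Y-\lambda(Y))\phi\|=O(n^{1/2})\|\phi\|$.
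\end{proof}

The second lemma translates back. It adapts Vogan's comparison of norms of infinitesimal characters \cite{Vo}.

\begin{lemma}\label{lem:8}
Let $\pi$ be an irreducible $(\g,K)$-module with infinitesimal character $[\Lambda]\in[E]$, and put $\kappa=\kappa(\Lambda)$. Consider chains from $[\Lambda]$ as in Proposition \ref{prop:2}(a). Suppose that each $\Phi_k(\pi)$ has an irreducible quotient which is a subquotient of some $I(\chi_k)$, where $\chi_k$ is weakly fair with parameter $\lambda_k$. If $\kappa>0$, suppose also that $|\Re\lambda_{k,s}|=o(|\lambda_{k,c}|)$.

Then, along a subsequence, the datum is constant and $\pi$ is a summand of $I(\chi)$, where $\chi$ is unitary and weakly fair, with
\[
\lambda_s=i\Im\lambda_{k,s},\qquad\lambda_c=\lim\kappa\,\lambda_{k,c}/|\lambda_{k,c}|\quad(\lambda_c=0\text{ if }\kappa=0).
\]
\end{lemma}

\begin{proof}
The adjoint of $\Phi_k$ runs through the chain backwards with the dual modules, and is exact. So $\pi$ is a subquotient of its value on $I(\chi_k)$. At each step, move the tensor product inside both inductions by the Mackey isomorphisms \cite{KV}, filter by irreducible $L$-modules, and use the long exact sequences. We find that $\pi$ is a subquotient of $\Ind_P^G\mathcal R^i(\sigma)$ for an irreducible finite-dimensional representation $\sigma$ of $L$. The infinitesimal characters of the intermediate $L$-modules, shifted by $\rho(\mathfrak u)$, form a path from that of $\sigma$, say $\zeta_0$, to $\lambda_k+\rho(\fl)$. There are finitely many choices for the datum, $i$ and $\sigma$, so we may take them constant.

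Write $\zeta_0=\lambda+\zeta'$, with $\lambda$ central in $\fl$ and $\zeta'$ in the span of the roots of $\fl$. Then $|\zeta'|\geq m$, with equality only if $\sigma$ is trivial on $[\fl,\fl]$. In that case $\sigma$ is a character, because $L$ is generated by an abelian Cartan subgroup and the connected derived group. Since $|\Re\zeta_0|^2=\kappa^2+m^2$, we have $|\Re\lambda|\leq\kappa$. This settles the case $\kappa=0$.

If $\kappa>0$, the total shift of the path is $\Re\lambda_k+O(1)$. As the chains are outward,
\[
\liminf\ip{\Re\lambda,\Re\lambda_k}/|\Re\lambda_k|\geq\kappa .
\]
Hence $|\Re\lambda|=\kappa$ and $|\zeta'|=m$, and $\Re\lambda$ is the stated limit. In both cases $\sigma$ is a unitary weakly fair character $\chi$. By the vanishing and unitarity theorems, $\mathcal R^i=\mathcal R$ and $\pi$ is a summand.
\end{proof}

\begin{theorem}\label{thm:1}
Every irreducible unitary representation in the support of $L^2(X)$ is a summand of $I(\chi)$, for some datum and some unitary weakly fair character $\chi$ with $\lambda(\chi)\in\Mo$.
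\end{theorem}

\begin{proof}
The set of these summands is closed in the unitary dual. Indeed, the infinitesimal character is continuous, and a bound on it leaves finitely many data and a compact set of $\chi$. So it suffices to treat the irreducible $\pi\subset\cH_\Lambda$ for almost every $[\Lambda]$. We may assume that $\Re\Lambda\in\cL$, and that $[\Lambda]$ avoids the null sets of Lemma \ref{lem:6} for all non-zero $\xi_0\in\cL\cap\fa$ and all rational $\eps$.

The vectors $\phi_\Lambda$, $\phi\in\cS_0$, form a dense semisimple $(\g,K)$-submodule of $\cH_\Lambda$. So some $\phi_\Lambda$ generates a copy of $\pi$. By Proposition \ref{prop:3}, after multiplying by finitely many $p_x$ we may assume that the spectrum of $\phi$ lies in $\{\kappa\leq\kappa(\Lambda)\}$. Take an outward sequence for $\phi_\Lambda$, with $p$ from Proposition \ref{prop:4}. Let $\tau$ be the set of $K$-types of $T_k(F^{(k)})\phi_\Lambda$.

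Consider the finitely many families of Proposition \ref{prop:4} which contain a $K$-type in $\tau$. If $\kappa(\Lambda)>0$, retain only those with a unitary member whose infinitesimal character lies in $\mathcal C_k$, where we take $\xi_0=\xi$. Let $\mathsf J\subset\mathsf H_\tau$ be the annihilator of these families. For $a\in\mathsf J$ and $\psi\in\cS_0$, Proposition \ref{prop:4} shows that $p^*a^*\psi$ is zero if $\kappa(\Lambda)=0$, and has no spectrum in $\mathcal C_k$ otherwise. By Lemma \ref{lem:6} and $p(\Lambda'_k)\neq0$, the ideal $\mathsf J$ kills $T_k(F^{(k)})\phi_\Lambda$ for large $k$. This space generates a non-zero quotient of $\Phi_k(\pi)$. So $\Phi_k(\pi)$ has an irreducible quotient $\pi'$ with $\pi'_\tau\neq0$ and $\mathsf J\pi'_\tau=0$.

The $\tau$-part of a family is an $\mathsf H_\tau$-module which is free of finite rank over $\C[\fb_\C]$, and finitely generated over $\Z$. So $\mathsf H_\tau/\mathsf J$ embeds in a finite sum of such modules. By the Artin--Rees lemma, each of its simple modules is a subquotient of a fibre. Thus $\pi'$ is a subquotient of a member $I(\chi_k)$, possibly non-unitary, of one of our families.

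Suppose $\kappa(\Lambda)>0$. Then $|\lambda_{k,c}|\geq(1-\eps)|\nu_k|-m$, while $|\Re\lambda_k|=|\nu_k|+O(1)$. Letting $\eps\to0$ along a subsequence, we get $|\Re\lambda_{k,s}|=o(|\lambda_{k,c}|)$. So in both cases Lemma \ref{lem:8} gives $\pi\subset I(\chi)$.

It remains to locate $\lambda(\chi)=\lambda_c+\lambda_s$. The families are complete, so Lemma \ref{lem:7} applies to $\lambda_{k,c}+t\lambda_s$ for all real $t$. If $\kappa(\Lambda)>0$, take $t=|\lambda_{k,c}|/\kappa(\Lambda)$, divide by $t$ and let $k\to\infty$. If $\kappa(\Lambda)=0$, fix $k$, divide by $t$ and let $t\to\infty$. Since $\Mo$ is a closed cone, $\lambda(\chi)\in\Mo$.
\end{proof}

\begin{remark}\label{rem:1}
Fix a datum, and let $A$ be the set of $\lambda\in i\g_\R^*$ which are central in $\fl$ and whose orbit meets $i\h_\R^\perp$. It is semialgebraic, of dimension at most $\dim\fa$. By (K1) and the slice theorem, every $\lambda\in\Mo$ with centralizer $\fl$ lies in $\overline A$. As $\dim(\overline A\setminus A)<\dim\fa$, the orbit of $\lambda(\chi)$ itself meets $i\h_\R^\perp$, unless $[\lambda(\chi)]$ lies in a fixed proper algebraic subset of $[\fa_\C]$.
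\end{remark}

\section{Discrete series}\label{sec:8}

Theorem \ref{thm:1} leaves open the possibility that a discrete series representation is embedded in a continuous family. To treat this case we show that square integrable eigenfunctions decay a little faster than square integrability requires.

Embed $\bX$ as a closed orbit in a representation defined over $\R$, and put $r(x)=1+\|x\|^2$ for a $K$-invariant Euclidean norm. Then $r$ is proper on $X$, and $|ur|\leq C_ur$ for $u\in\U$. Let $\Pi_\Lambda$ be the orthogonal projection to the $[\Lambda]$-eigenspace of $L^2(X)$.

\begin{lemma}\label{lem:9}
Let $\cV$ be a holonomic $\D$-module, over any field containing $\C$. Then $\cV/\fm_\Lambda\cV$ is finitely generated over $\U\otimes\D^{\bG}$.
\end{lemma}

\begin{proof}
Let $\widetilde\cV$ be the pullback of $\cV$ to $\bG$. It suffices to show that $\widetilde\cV/\fm_\Lambda\widetilde\cV$ is finitely generated over $\U\otimes\U$, acting by left and right translations. Indeed, by Hilbert's theorem its $\bH$-invariants $\cV/\fm_\Lambda\cV$ are then finitely generated over $\U\otimes\U^{\bH}$.

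Regard the sheaf $\D_\Lambda$ of twisted differential operators on $\B$ as a holonomic twisted $\D$-module on $\B\times\B$. It has no higher cohomology, and its global sections are $\U/\fm_\Lambda\U$. Let $\mathcal K$ be the image of $\D_\Lambda\boxtimes\cO_{\bG}$ under the automorphism $(y_1,y_2,g)\mapsto(y_1,g^{-1}y_2,g)$ of $\B\times\B\times\bG$. Then
\[
R\Gamma(\mathcal K)=(\U/\fm_\Lambda\U)\otimes\C[\bG]=\D(\bG)/\fm_\Lambda\D(\bG).
\]
The Leibniz rule identifies the actions. Vector fields on the third factor act by transposed right multiplication. The two flag varieties give left multiplication by the two copies of $\U$. Hence $\widetilde\cV/\fm_\Lambda\widetilde\cV$ is the zeroth hypercohomology on $\B\times\B$ of the complex $\mathcal K\otimes^L_{\D(\bG)}\widetilde\cV$. This complex is a direct image of a tensor product of holonomic modules, so its cohomology sheaves are coherent twisted $\D$-modules. The cohomology groups of such modules on $\B\times\B$ are finitely generated over $\U\otimes\U$.
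\end{proof}

\begin{lemma}\label{lem:10}
If $f\in\Pi_\Lambda\cS$, then $r^\eps f\in L^2(X)$ for some $\eps>0$.
\end{lemma}

\begin{proof}
We follow Bernstein's method \cite{Be}. The projection $\Pi_\Lambda$ is central in the von Neumann algebra generated by $G$. So $\Pi_\Lambda\cS$ is stable under $B=\U\,\D^{\bG}$.

The $\D$-bimodule $\cV=\C(s)\otimes\D[r^{-1}]\,r^s$ is a holonomic module on $\bX\times\bX$ over $\C(s)$. By Lemma \ref{lem:9} for $\bG\times\bG$, its quotient by $\fm_\Lambda\cV+\cV\fm_\Lambda$ is a finitely generated $B$-bimodule over $\C(s)$. The generators may be taken of the form $a_ir^{s+k}$, with $k$ fixed and $a_i\in\C[\bX][r^{-1}]$ bounded on $X$. Express $r^{s+k+1}$ in terms of them, replace $s$ by $s-k$, and clear denominators. Now apply the resulting identity to $f$ and pair with $f$. For $\Re s\ll0$ we obtain
\[
b(s)\int_Xr^{s+1}|f|^2=\sum c_i(s)\int_Xa_ir^sf_i\overline{f_i'},\qquad f_i,f_i'\in\Pi_\Lambda\cS,
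\]
with polynomials $b\neq0$ and $c_i$. The right side is holomorphic for $\Re s<0$. So $\int r^s|f|^2$ continues meromorphically to $\Re s<1$. It is bounded as $s\uparrow0$, hence holomorphic at $0$. By Landau's theorem on Laplace transforms of positive measures, it converges for some $s>0$.
\end{proof}

\begin{theorem}\label{thm:2}
Every irreducible subrepresentation $\pi$ of $L^2(X)$ is a summand of $\mathcal R(\chi)$, for a datum with $M=G$ and a unitary weakly fair character $\chi$ such that $\lambda(\chi)$ is elliptic and lies in $\Mo$.
\end{theorem}

\begin{proof}
Let $[\Lambda]$ be the infinitesimal character of $\pi$, and choose $f\in\Pi_\Lambda\cS_0$ generating a copy of $\pi$. Take an outward sequence for $f$. Since $\Im\Lambda'_k$ lies in a finite set, we can choose $p$ so that $x'=\Re\Lambda_k'$ has the following properties. It is very regular, it lies on no $wE\neq E$, and every $\vartheta\in\Theta$ fixing it fixes $E$ pointwise. By (U1), the only point of the spectrum which can have real part $x'$ is then $[x']$.

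Fix a large $k$, and let $D\in T_k(F^{(k)})$. We claim that
\begin{equation}\label{eq:10}
(Df)(\psi)=0\qquad\text{for all }\psi\in\cS_0\text{ with }\Pi_{\Lambda_k'}\psi=0 .
\end{equation}

We first make two reductions, using Proposition \ref{prop:3}. Multiply $\psi$ by the adjoints of finitely many $p_x$. If $\Lambda'_k$ is not real, multiply it also by the adjoint of an element of $\Z$ which vanishes at $x'$ but not at $\Lambda_k'$. This changes $(Df)(\psi)$ by a non-zero factor. So we may assume that $|\Re\zeta|\leq|x'|-c$ on the spectrum of $\psi$, for some $c>0$.

Next multiply $D$ on the right by finitely many $p_x$, independent of $k$ and non-zero at $\Lambda$. On the $K$-types of $f$, the function $\varrho$ is then non-zero only at points with real part $\rho_X+\xi_2$, where $\xi_2$ runs through a finite set and $|\xi_2|\leq\kappa(\Lambda)$. Let $\nu$ be a shift of $D$. There is $\xi_1$ with $|\xi_1|=\kappa(\Lambda)$ and $|\rho_X+\xi_1+\nu|=|x'|$, and $\xi_1$ is zero or nearly parallel to $\nu$. Now $\ip{\xi_1-\xi_2,\xi_1}>0$ unless $\xi_2=\xi_1$. So for large $k$,
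\[
|x'|^2-|\rho_X+\xi_2+\nu|^2=|\xi_1|^2-|\xi_2|^2+2\ip{\xi_1-\xi_2,\nu}\geq0 .
\]
Thus for $Y=x'$, all the relevant poles \eqref{eq:4} have real part at most $|x'|^2$. We may assume $\dim X>0$, and hence $x'\neq0$.

For $\phi\in L^2(X)$ with the $K$-types of $f$, let $\Psi_t(\phi)$ be $e^{-t|x'|^2}$ times the right side of \eqref{eq:6}. Apply \eqref{eq:5} on the boundary of the $1/t$-neighborhood of the poles. This gives the first of the following estimates for $t\geq1$, and Lemma \ref{lem:5} gives the second, with $c'>0$:
\[
|\Psi_t(\phi)|\leq Ct^N\|\phi\|,\qquad\qquad|\Psi_t(\phi)|\leq Ce^{-c't}\|D\phi\|\quad(\phi\in\cS).
\]
Put $f_t=g(e^{-\gamma t}r)f$, where $g$ is a test function equal to $1$ near $0$. Then $\|Df_t\|\leq Ce^{N'\gamma t}$, and $\|f-f_t\|\leq Ce^{-\eps\gamma t}$ by Lemma \ref{lem:10}. For small $\gamma>0$, it follows that $\Psi_t(f)=\Psi_t(f_t)+\Psi_t(f-f_t)$ tends to $0$. On the other hand,
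\[
\Psi_t(f)=(Df)(\psi)\;e^{-t|x'|^2}\Res\frac{e^{tu}}{P(u,\Lambda'_k)} .
\]
The factor after $(Df)(\psi)$ does not tend to $0$, because $P(u,\Lambda'_k)$ has a zero with real part $|x'|^2$. This proves \eqref{eq:10}.

By \eqref{eq:10}, $\Pi_{\Lambda'_k}\neq0$, and hence $\Lambda'_k=x'$. Moreover, the elements of $T_k(F^{(k)})f$ are $K$-finite antilinear forms on the semisimple module $\Pi_{\Lambda'_k}\cS_0$. So $\Phi_k(\pi)$ has an irreducible quotient in the discrete series of $X$. By (HO) it equals $I(\chi_k)$, with $\lambda_{k,s}=0$ and $M=G$. The theorem now follows from Lemmas \ref{lem:8} and \ref{lem:7}.
\end{proof}

\section{The case of generalized Stiefel manifolds}

We conclude with an example. Let $G=\mathrm{SO}(p,q)$ and $n=p+q$. Let $V\subset\R^{p,q}$ be a non-degenerate subspace of signature $(k_+,k_-)$ and dimension $k$, with $n\geq2k+3$. Put $H=\mathrm{SO}(V^\perp)\times H'$, where $H'$ is any reductive algebraic subgroup of $\mathrm{SO}(V)$. For $H'=\mathrm{SO}(V)$ the space $X$ is symmetric. For trivial $H'$ it is an indefinite Stiefel manifold, for which discrete series were constructed in \cite{Ko2}. In general $X$ is neither real spherical nor tempered.

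The space $\q$ contains all skew maps which exchange $V$ and $V^\perp$, and its elements map $V^\perp$ to $V$. So a generic element has rank $2k$ and distinct non-zero eigenvalues, and its image contains $V$. Therefore $\fl_X=\mathfrak{so}(n-2k)\oplus\C^k$, whatever $H'$ is. The group $L$ of a datum has the form $\mathrm{SO}(p',q')\times T$, with $p'+q'=n-2k$ and $T$ a torus of dimension $k$.

By Theorem \ref{thm:1}, every representation in the support of $L^2(X)$ is a summand of one induced from a unitary character $\chi$ of such a group. Suppose that $\lambda(\chi)$ has centralizer $\fl$. Since it lies in $\Mo$, its image as an endomorphism contains a subspace isometric to $V$. This means that
\[
p-p'\geq k_+,\qquad q-q'\geq k_- .
\]
By Theorem \ref{thm:2}, the whole discrete series of $X$ consists of summands of weakly fair derived functor modules. Whenever $\lambda(\chi)$ has centralizer $\fl$, the Levi subgroup is
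\[
L=\mathrm{SO}(2)^k\times\mathrm{SO}(p-2a,q-2b),\qquad a+b=k,\quad 2a\geq k_+,\quad 2b\geq k_- .
\]

\end{document}
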